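\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\kbar}{\bar\kappa}
\newcommand{\Ct}{\widetilde C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\title{On rational plane curves with one cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Orevkov's curves are the only rational unicuspidal plane curves whose complement is of log general type. Combined with earlier work in lower Kodaira dimension, this completes the classification of rational unicuspidal curves in $\cp$. The proof views the curve as a PL sphere, and draws on definite fillings of surgeries along torus knots, Heegaard Floer correction terms, and rulings of rational surfaces.
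\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{cusp} of a complex curve is a singular point with a single local branch. For a curve $C\subset\cp$, write $\kbar(C)$ for the logarithmic Kodaira dimension of $\cp\setminus C$. Write $\Ct$ for the strict transform of $C$ in its minimal embedded resolution with normal crossings.

\begin{defn}
A curve $C\subset \cp$ is \emph{rational unicuspidal} if it is irreducible and rational, and has exactly one singular point, which is a cusp.
\end{defn}

Which rational unicuspidal curves exist? Those with $\kbar=-\infty$ were determined by Kashiwara \cite{Ka}, see also \cite{MS}. Tsunoda \cite{Ts} showed that $\kbar=0$ does not occur, and Tono \cite{To1} classified the curves with $\kbar=1$. In the remaining case $\kbar=2$, Orevkov \cite{Or} found two sequences $C_{4n}$ and $C_{4n}^*$, $n\geqslant1$. Their degrees are $F_{4n+2}$ and $2F_{4n+2}$, and their cusps have multiplicities $F_{4n}$ and $2F_{4n}$, where $F_i$ is the $i$th Fibonacci number. We show that there are no others.

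\begin{theorem}\label{thm:main}
A rational unicuspidal curve with $\kbar=2$ is projectively equivalent to one of Orevkov's curves $C_{4n}$, $C_{4n}^*$.
\end{theorem}

\begin{corollary}
Every rational unicuspidal plane curve is one of Kashiwara's curves, one of Tono's curves, or one of Orevkov's curves.
\end{corollary}

Tono \cite{To2} proved Theorem~\ref{thm:main} under the hypothesis $\Ct^2=-2$. The new ingredient is the following.

\begin{theorem}\label{thm:line}
If $C$ is rational unicuspidal and $\Ct^2\leqslant-3$, then $\cp\setminus C$ contains a curve isomorphic to the affine line.
\end{theorem}

Curves with $\Ct^2\leqslant -3$ do exist: for each $a\geqslant 3$, Tono's list contains one of degree $a^2+1$ with $\Ct^2=1-a$.

Several other cases of the classification were known. Fern\'andez de Bobadilla, Luengo, Melle-Hern\'andez and N\'emethi \cite{FLMN2} treated cusps with one Puiseux pair, Bodn\'ar \cite{Bo} cusps with two, and DeVleming and Singh \cite{DS} curves of degree at most $30$. Liu \cite{Li} studied the numerical consequences of the Borodzik--Livingston theorem, on which we also rely. Palka and Pe{\l}ka \cite{PP1,PP2} classified all rational cuspidal curves with $\kbar=2$ assuming Palka's Negativity Conjecture \cite{Pa}. That conjecture holds for Orevkov's curves, so Theorem~\ref{thm:main} proves it for unicuspidal curves with $\kbar=2$. To our knowledge, no unconditional classification was known for arbitrary degree and number of Puiseux pairs.

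Our starting point is the method of Golla and Scaduto \cite{GS}. They regard a cuspidal curve as a PL sphere, whose complement is a definite filling of a surgery along the link of its singularities. To restrict a filling, they attach definite $2$-handle cobordisms until the boundary is a manifold whose fillings are understood, and then apply correction terms. We turn this scheme on the curve itself. Its link is a cable, and a definite cobordism removes the companion. This leads to a surgery along a torus knot, where a theorem of Owens and Strle \cite{OS} applies. The resulting inequality says that $\Ct$ lies in a fiber of a ruling of the resolution. The correction terms, in the form found by Borodzik and Livingston \cite{BL}, then produce a curve contained in another fiber, and one of its components is the desired affine line. Rulings of this kind, for $\Ct^2=-2$, go back to Tono \cite{To2}.

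\subsubsection*{Outline.} Section~\ref{sec:curves} describes the resolution. Section~\ref{sec:obs} derives the numerical obstructions, and Section~\ref{sec:con} constructs the affine line and proves Theorems~\ref{thm:main} and~\ref{thm:line}.

\section{Distinguished curves}\label{sec:curves}

Let $C$ be rational unicuspidal of degree $d$, with cusp $P$ of multiplicity $\beta$, and put $e=-\Ct^2$. Every curve in the list of \cite{FLMN2} has $e\leqslant2$. Until Section~\ref{ss:proofs} we therefore assume:
\[
e\geqslant3,\quad\text{and $P$ has at least two Puiseux pairs.}
\]
The facts on resolutions recalled in this section can be found in \cite{EN,Wa}.

Let $X\to\cp$ be the resolution, $Q$ its exceptional divisor, and $D=Q\cup\Ct$. A \emph{curvette} of a component $V\subset Q$ is the image $\gamma_V$ in $\cp$ of a small disc transverse to $V$ at a general point. Let $m_i$ be the multiplicities of $\gamma_V$ at the points blown up in order to create $V$, and set
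\[
N(V)=\sum m_i^2,\qquad \lambda(V)=1+\sum m_i .
\]
Then $N(V)$ is the intersection number of two general curvettes of $V$, and $\lambda(V)$ is the log discrepancy of $V$.

The link of $P$ is the $(p,q)$-cable of a non-trivial algebraic knot $J$, of genus $g$. The first blow-ups resolve a singularity with link $J$. They create a subtree $Q_J\subset Q$, whose last curve $B$ has two neighbors in $Q_J$. We have $q=pN(B)+k$ with $k\geqslant1$.

The remaining blow-ups are toric. They create a chain starting at $B$, whose components $V$ are labeled by primitive vectors $(p_V,q_V)$, in order of increasing slope $q_V/p_V$. The label of $B$ is $(1,N(B))$. The last curve $E_*$, which is the only $(-1)$-curve in $Q$, has label $(p,q)$, and the germ of $C$ is a curvette of $E_*$. For $V,V'$ in the chain,
\begin{equation}\label{eq:toric}
\gamma_V\cdot\gamma_{V'}=\min\{p_Vq_{V'},\,p_{V'}q_V\},\qquad \lambda(V)=q_V-(2g-1)p_V .
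\end{equation}
For $V\subset Q_J$ and $V'$ in the chain, $\gamma_V\cdot\gamma_{V'}=p_{V'}\sigma_V$, where $\sigma_V=\gamma_V\cdot\gamma_B\leqslant N(B)$.

Removing $E_*$ splits $Q$ into two parts. The \emph{twig} consists of the components of slope greater than $q/p$, and its tip has $p_V=1$. The rest is the \emph{main branch}. Put $\sigma_V=q_V$ for the components of the chain that lie in the main branch. Then $\gamma_V\cdot C$ equals $p_Vq$ on the twig and $p\sigma_V$ on the main branch.

The numbers $\sigma_V$, $V\subset Q_J$, generate the semigroup $\Gamma_J$ of $J$, which has $g$ gaps and contains all integers $\geqslant 2g$. Its least positive element is $\beta/p\geqslant2$. The semigroup $\Gamma$ of $P$ consists of the numbers $p\sigma+tq$ with $\sigma\in\Gamma_J$ and $0\leqslant t<p$, and this expression is unique.

Computing $\Ct^2$ and the genus of $C$ gives
\begin{equation}\label{eq:basic}
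pq=d^2+e,\qquad (2g-1)p=q-3d+1-e,\qquad \lambda(E_*)=3d-1+e .
\end{equation}
We will also use an inequality of Orevkov \cite{Or}:
\begin{equation}\label{eq:orevkov}
pq\leqslant\beta\,(\lambda(E_*)-\beta).
\end{equation}
It is an equality for one Puiseux pair, and follows in general by induction from $pq=p^2N(B)+pk$ and $\lambda(E_*)=p\lambda(B)+k$.

\begin{lemma}\label{lem:local}
If $V\subset Q$ and $Z,Z'$ are plane curves with no common component, then
\[
(Z\cdot Z')_P\geqslant\ord_V(Z)\ord_V(Z')/N(V).
\]
\end{lemma}

\begin{proof}
Contract all components of $Q$ other than $V$. On the resulting normal surface $V^2=-1/N(V)$, and the strict transforms of $Z$ and $Z'$ have non-negative intersection over $P$.
\end{proof}

A \emph{contact curve} is a plane curve $Z$, possibly reducible or non-reduced, which has degree less than $d$ and meets $C$ only at $P$. We use the same letter for its strict transform. Since $d\deg Z<pq$, it misses $E_*$, and hence $\Ct$. Thus
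\begin{equation}\label{eq:ts}
d\deg Z=t(Z)\,q+s(Z),\qquad t(Z)=\sum_{\text{twig}}p_V\,(Z\cdot V),\qquad s(Z)=\sum_{\text{main}}p\sigma_V\,(Z\cdot V).
\end{equation}
Here $0\leqslant t(Z)<p$, so $t(Z)$ and $s(Z)$ are determined by $\deg Z$.

Finally, we fix the following integers. Let $1\leqslant u\leqslant p/2$, $u'$ and $\varepsilon=\pm1$ satisfy $uq-pu'=\varepsilon$, and set
\[
\eta=\tfrac12(1-\varepsilon),\qquad r=p-eu,\qquad ud=pj_0+\rho\quad(0\leqslant\rho<p).
\]
The two neighbors of $E_*$ in $Q$ have labels $(u,u')$ and $(p-u,q-u')$. We call the first one $E$. It lies in the main branch if $\varepsilon=1$, and in the twig if $\varepsilon=-1$.

\section{Obstructions}\label{sec:obs}

\subsection{Constraints from surgery cobordisms}

Owens and Strle define $m(K)$ as the infimum of the positive rational numbers $n$ for which $S^3_n(K)$ bounds a smooth negative definite $4$-manifold. Their computation for torus knots, which rests on Donaldson's theorem, includes the following.

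\begin{theorem}[{\cite[Theorem 2]{OS}}]\label{thm:os}
Let $0<h<p$ be the inverse of $q$ modulo $p$, and $0<h'<q$ the inverse of $p$ modulo $q$. Then $m(T_{p,q})$ equals either $pq-p/h$ or $pq-q/h'$.
\end{theorem}

\begin{prop}\label{prop:r}
We have $r\geqslant0$.
\end{prop}

\begin{proof}
Let $K$ be the link of $P$. A regular neighborhood of the PL sphere $C$ is the trace of $d^2$-surgery along $K$. Its complement, with orientation reversed, is a rational homology ball $W$ with boundary $S^3_{d^2}(K)$.

The knot $J$ is positive, so it can be unknotted by changing positive crossings to negative ones. Attach $(-1)$-framed $2$-handles to $W$ along the corresponding crossing circles, chosen disjoint from the solid torus around $J$ that contains $K$. These circles form an unlink and have linking number zero with $J$. The result is therefore negative definite. Blowing the circles down unknots $J$ and preserves its Seifert framing, so the new boundary is $S^3_{d^2}(T_{p,q})$.

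Hence $pq-e\geqslant m(T_{p,q})$. From $ph'+qh=pq+1$ we get $q/h'<p/(p-h)$. Theorem~\ref{thm:os} now gives $e\leqslant p/\min\{h,p-h\}=p/u$.
\end{proof}

\subsection{Heegaard Floer correction terms}

The next statement was conjectured in \cite{FLMN1}, and proved in \cite{BL} from the vanishing of the correction terms of $S^3_{d^2}(K)$ that extend over $W$. The cases $j\geqslant d-2$ are the genus formula.

\begin{theorem}[\cite{BL}]\label{thm:bl}
For $0\leqslant j<d$, the set $\Gamma\cap[0,jd]$ has $\binom{j+2}{2}$ elements.
\end{theorem}

\begin{lemma}\label{lem:realize}
\emph{(i)} We have $d\geqslant3p$, $q>3d$ and $\beta>d/3$.

\emph{(ii)} Suppose $1\leqslant j<d$ and $jd=tq+s$, where $t\geqslant0$, $p\mid s$ and $s>q-3d+1-e$. Then there is a contact curve $Z$ of degree $j$ with $t(Z)=t$ and $s(Z)=s$.
\end{lemma}

\begin{proof}
(i) Since $p<d$, we have $q>d^2/p>d$. By Theorem~\ref{thm:bl} with $j=1$, exactly three elements of $\Gamma_J$ are at most $d/p$. Thus $3\beta>d$, and $d/p\geqslant3$ because $1\notin\Gamma_J$. It follows that $q>3d$.

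(ii) By \eqref{eq:basic} we have $s/p\geqslant2g$, so $jd\in\Gamma$. The forms of degree $j$ restrict injectively to $C$, so their orders at $P$ take $\binom{j+2}2$ distinct values in $\Gamma\cap[0,jd]$. By Theorem~\ref{thm:bl} all values are taken, including $jd$.
\end{proof}

Multiplying the congruence $q\equiv3d-1+e \pmod p$ by $u$ shows that there is an integer $c$ with
\begin{equation}\label{eq:c}
3\rho=u+r+\varepsilon+cp .
\end{equation}
Define $y$ by
\begin{equation}\label{eq:y}
2py=cp^2+ur-\rho^2 ,
\end{equation}
and write $R(z)=\#(\Gamma_J\cap[0,z])$. The following identity isolates the part of Theorem~\ref{thm:bl} that does not involve $J$.

\begin{lemma}\label{lem:window}
The number $y$ is an integer, $y\geqslant\eta$, and $j_0d\equiv(\varepsilon y+\eta u)q\pmod p$. Let $i\geqslant1$ and $m$ be integers with $iu<p$, $m>i\rho/p-3$ and $j:=ij_0+m<d$. Then
\begin{equation}\label{eq:window}
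\sum_{w=0}^{i-1}\left\lfloor\frac{iy+m\rho-wu-\eta}{p}\right\rfloor+\sum_{t=iu}^{p-1}R\Big(\frac{jd-tq}{p}\Big)=\frac{(m+1)(m+2)}2+c\,\frac{i(i-1)}2-i .
\end{equation}
If $m\leqslant i\rho/p$, the second sum vanishes.
\end{lemma}

\begin{proof}
Put $T=iu$, $\theta=T/p$ and $\varphi=\theta d-j=i\rho/p-m$. Then $\varphi\leqslant3-1/p$, and in particular $j>0$. Call the second sum $\Sigma$. If $\varphi\geqslant0$, then $jd\leqslant\theta d^2<Tq$, so $\Sigma=0$.

For $t<T$ we have $jd-tq\geqslant q-3d+d/p-\theta e>(2g-1)p$. Moreover $R(z)=\lfloor z\rfloor+1-g$ for $z\geqslant2g-1$. So Theorem~\ref{thm:bl} reads
\[
\sum_{t=0}^{T-1}\Big(\Big\lfloor\frac{jd-tq}{p}\Big\rfloor+1-g\Big)+\Sigma=\binom{j+2}2 .
\]
Let $S(n)$ be the least non-negative residue of $n$ modulo $p$, minus $(p-1)/2$. Substitute $\lfloor n/p\rfloor=(n-S(n)-(p-1)/2)/p$, and eliminate $g$ and $q$ using \eqref{eq:basic}. This gives
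\begin{equation}\label{eq:w1}
\Sigma=\frac1p\sum_{t=0}^{T-1}S(jd-tq)-\Psi,\qquad \Psi=\frac{(\varphi-1)(2-\varphi)+e\theta(1-\theta)}2 .
\end{equation}

Next, for every integer $n$,
\begin{equation}\label{eq:w2}
\sum_{t=0}^{T-1}S(n-tq)=\sum_{w=0}^{i-1}S\big(un+\eta(T-1)-wu\big).
\end{equation}
Indeed, both sides have mean zero as functions on $\Z/p\Z$. On passing from $n-1$ to $n$, both change by $T-p$ if $n\equiv tq$ for some $0\leqslant t<T$, and by $T$ otherwise.

For $(i,m)=(1,0)$ we have $\Sigma=0$, and \eqref{eq:c} and \eqref{eq:y} give $p\Psi=y-\eta-(p-1)/2$. By \eqref{eq:w1} and \eqref{eq:w2}, $y-\eta$ is the least non-negative residue of $j_0\rho+\eta u-\eta$. This proves the first sentence of the lemma.

It follows that, for $n=jd$, the right side of \eqref{eq:w2} is $\sum_wS(iy+m\rho-wu-\eta)$. Finally, expanding with \eqref{eq:c}, \eqref{eq:y} and $eu=p-r$ gives
\[
\sum_{w=0}^{i-1}\left\lfloor\frac{iy+m\rho-wu-\eta}{p}\right\rfloor
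=\frac{(m+1)(m+2)}2+c\,\frac{i(i-1)}2-i+\Psi-\frac1p\sum_{w=0}^{i-1}S(iy+m\rho-wu-\eta).
\]
Adding this to \eqref{eq:w1} yields \eqref{eq:window}.
\end{proof}

\subsection{The numerical type of the last Puiseux pair}

\begin{prop}\label{prop:c}
We have $c=0$. Thus
\begin{equation}\label{eq:main}
3\rho=u+r+\varepsilon,\qquad 2py=ur-\rho^2,
\end{equation}
and moreover $\rho\geqslant1$ and $r\geqslant1$.
\end{prop}

\begin{proof}
We apply \eqref{eq:window} with $m\in\{0,-1\}$, so the second sum vanishes. The pairs $(i,m)=(1,0)$ and $(1,-1)$ give $0\leqslant y-\eta<\rho$, so $\rho\geqslant1$. By Proposition~\ref{prop:r} we have $p\geqslant3u$. If equality held, then $p=3$ and $r=0$, and \eqref{eq:y} would give $3\mid\rho$. Hence $p>3u$. Since $u+r+\varepsilon=p-(e-1)u+\varepsilon$ lies in $[0,p-1]$, we have $c\in\{0,1,2\}$.

\textbf{Case $c=2$.} For $(i,m)=(2,0)$ the two floors add up to $1$. The smaller one is then at most $0$, so $2y-p\leqslant u+\eta-1$. On the other hand, $\bar\rho=p-\rho=((e-1)u-\varepsilon)/3$ is at most $p/3$, and
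\[
2y-p=\frac{\bar\rho(2p-\bar\rho)+ur}{p}\geqslant\frac53\bar\rho\geqslant\frac59(2u-\varepsilon)>u+\eta-1 .
\]
This is a contradiction.

\textbf{Case $c=1$.} Now $3\rho=2p-(e-1)u+\varepsilon$. For $(i,m)=(2,-1)$ the floors add up to $-1$, so the smaller one is negative. For $(i,m)=(3,0)$ they add up to $1$, so the largest one is positive. Thus
\begin{equation}\label{eq:c1}
2y\leqslant\rho+u+\eta-1,\qquad 3y\geqslant p+\eta .
\end{equation}
Together these give $(e-4)u\leqslant-2-\eta$, so $e=3$.

If $4u<p$, we may use $(i,m)=(4,0)$, as $4\rho<3p$. The four floors add up to $3$, so $4y-3u-\eta<p$, and \eqref{eq:c1} gives $p<9u$. In any case, then, $3<p/u<9$, which implies $-p^2+14pu-31u^2>0$. However, multiplying the first inequality of \eqref{eq:c1} by $9p$ and substituting \eqref{eq:y}, $r=p-3u$ and $3\rho=2(p-u)+\varepsilon$ gives
\[
(-p^2+14pu-31u^2)+9(1-\eta)p-\varepsilon(7p-4u)-1\leqslant0 .
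\]
The terms after the first bracket add up to $2p+4u-1$ or $7p-4u-1$, both positive. This is a contradiction.

So $c=0$, and $ur=2py+\rho^2>0$.
\end{proof}

\section{Constructions}\label{sec:con}

In this section we find the affine line. We argue by contradiction, and suppose until Section~\ref{ss:proofs} that $\cp\setminus C$ contains none. Then
\begin{equation}\label{eq:noline}
\text{no smooth rational curve $A\subset X$ with $A\not\subset D$ has $A\cdot D=1$.}
\end{equation}

\subsection{A ruling and a vertical curve}

For $1\leqslant i\leqslant e$, the vector $(p-iu,q-iu')$ has first coordinate at least $r\geqslant1$. We also have
\[
(q-iu')-N(B)(p-iu)=\big(k(p-iu)+\varepsilon i\big)/p .
\]
This integer is non-negative, since $e<p$, and it is positive for $i<e$. Hence these vectors label consecutive components $G_1,\dots,G_e$ of the chain, on the side of $E_*$ opposite to $E$. The curves $G_1,\dots,G_{e-1}$ are different from $B$ and have square $-2$. The divisor
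\[
\Phi=\Ct+eE_*+(e-1)G_1+\dots+G_{e-1}
\]
contracts to a smooth rational curve of square $0$, so it is a fiber of a ruling of $X$. Exactly two components of $D$ are horizontal: the section $G:=G_e$, and $E$, which has $E\cdot\Phi=e$.

Let $R_1$ be the part of $Q$ beyond $E$, and $R_2$ the part beyond $G$, as seen from $E_*$. Both are vertical, and $R_1$ is connected or empty unless $E=B$. Fibers are trees of smooth rational curves with normal crossings. So a vertical curve outside $D$ meets each connected component of $R_1\cup R_2$ at most once, and at most one such curve joins two given components.

For a contact curve $Z$, define
\[
x(Z)=\frac{t(Z)}{\deg Z}\quad\text{if }\varepsilon=1,\qquad x(Z)=\frac{s(Z)}{q\deg Z}\quad\text{if }\varepsilon=-1 .
\]
This is a weighted average of the values of $x$ on the components of $Z$.

\begin{lemma}\label{lem:bezout}
Distinct irreducible contact curves $Z,Z'$ satisfy $x(Z)+x(Z')\geqslant(r-e/q)/d$.
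\end{lemma}

\begin{proof}
Since $E$ is adjacent to $E_*$, \eqref{eq:toric} gives $N(E)=uu'$ and $\ord_E(Z)=u\,s(Z)/p+u'\,t(Z)$. By \eqref{eq:ts},
\[
p\ord_E(Z)=(\omega-x(Z))\deg Z,
\]
where $\omega=ud$ if $\varepsilon=1$, and $\omega=pu'd/q$ if $\varepsilon=-1$. B\'ezout's theorem and Lemma~\ref{lem:local} give $(\omega-x(Z))(\omega-x(Z'))\leqslant p^2uu'$. The claim follows, because $\omega^2-p^2uu'=\omega(r-\eta e/q)/d$ by \eqref{eq:basic}.
\end{proof}

\begin{lemma}\label{lem:z0}
There is a contact curve $Z_0$ of degree $j_0$ with $t(Z_0)=\varepsilon y+\eta u$. It misses $E$ and $G_1,\dots,G_e$, so it is vertical. Moreover $2x(Z_0)<(r-e/q)/d$.
\end{lemma}

\begin{proof}
By \eqref{eq:main} we have $y<u/2$ and $y<r/2$, so $0\leqslant\varepsilon y+\eta u\leqslant u-1$. Also
\begin{equation}\label{eq:j0}
j_0d=uq-(eu+\rho d)/p,\qquad 1<(eu+\rho d)/p<d .
\end{equation}
Thus Lemmas~\ref{lem:realize} and~\ref{lem:window} provide $Z_0$. It misses $E$, because $\gamma_E\cdot C\geqslant uq-1>j_0d$.

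If $\varepsilon=1$, then $t(Z_0)=y<r\leqslant p_{G_i}$. If $\varepsilon=-1$, then $s(Z_0)<yq<rq-e\leqslant p\sigma_{G_i}$. In both cases $Z_0$ misses every $G_i$, and
\[
2x(Z_0)\leqslant\frac{2y}{j_0}=\frac{ur-\rho^2}{ud-\rho}.
\]
This is less than $(r-e/q)/d$ as soon as $\rho^2d>r\rho+eud/q$. The latter holds because $r\leqslant3\rho$, $eud/q<d/9$ and $d\geqslant9$.
\end{proof}

\subsection{The case $\varepsilon=1$}

By Lemma~\ref{lem:realize}, there is a contact curve with $t=0$, whose degree is the largest multiple of $p$ below $d$. Let $A$ be one of its components, so that $x(A)=0$. Some component $A'$ of $Z_0$ has $x(A')\leqslant x(Z_0)$, and Lemmas~\ref{lem:bezout} and~\ref{lem:z0} force $A'=A$. By the same argument, $A$ is the only irreducible contact curve with $t=0$.

The curve $A$ is vertical and misses $E$ and the twig, so it meets $D$ only in $R_1$. By \eqref{eq:noline}, $R_1$ is disconnected. Hence $E=B$, that is, $u=k=1$, and $A$ meets each of the two components of $Q_J-B$ once. Now \eqref{eq:main} gives $y=0$, $r=\rho^2$ and $3\rho=\rho^2+2$. So $\rho\in\{1,2\}$ and $p=e+\rho^2$.

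\textbf{Case $\rho=2$.} Here $p\geqslant7$. Apply \eqref{eq:window} with $(i,m)=(3,1)$. The first sum and the right side both vanish, and hence so does the second sum. But $jd-3q=((p-6)d-3e)/p>0$, so its first term is positive. This is a contradiction.

\textbf{Case $\rho=1$.} Here $p=e+1\geqslant4$ and $d\equiv1\pmod p$. Since $t(Z_0)=0$, we can write $j_0=p\ell$. Then \eqref{eq:basic} gives
\begin{equation}\label{eq:k1}
d=p^2\ell+1,\qquad N(B)=p^2\ell^2+2\ell,\qquad\lambda(B)=3p\ell+1 .
\end{equation}
There are contact curves with $t=0$ of degrees $p\ell$ and $p(\ell+1)$, and both are multiples of $A$. As $p$ divides $d\deg A$, we conclude that $\deg A=p$ and $\ord_B(A)=d$.

Let $b=\beta/p$. Applying \eqref{eq:window} with $(i,m)=(2,1)$ and $(3,2)$ gives
\[
R\big((p-2)\ell-1\big)\leqslant1,\qquad R\big((2p-3)\ell-1\big)\leqslant3 .
\]
We also know that $R(p\ell)=3$, by Theorem~\ref{thm:bl} with $j=1$. Thus $b\geqslant(p-2)\ell$, and $2b$ does not lie in the interval $(p\ell,(2p-3)\ell)$. So either $b\geqslant(p-\frac32)\ell$, or $p=4$ and $b=2\ell$.

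Lemma~\ref{lem:local}, applied to $A$ and a general line through $P$, shows that the multiplicity $\mu$ of $A$ at $P$ is at least $db/N(B)$. In the first alternative this gives $\mu=p-1$. In the second it gives $\mu=2$ or $\mu=3=p-1$.

The curve $A$ has two branches at $P$. One of them, $\gamma$, is a curvette of the last twig $T_J$ of $Q_J$. Recall that a curvette of the tip of $T_J$ has one Puiseux pair fewer than $J$, and that the other curvettes of $T_J$ have as many as $J$.

Suppose that $p=4$, $b=2\ell$ and $\mu=2$. Then $\gamma$ is smooth, so $J$ is a torus knot $T_{b,b'}$. From $bb'=N(B)$ we get $b'=8\ell+1$. Then $\lambda(B)=b+b'=10\ell+1$, contradicting \eqref{eq:k1}.

Suppose that $\mu=p-1$. Blowing up $P$ makes $A$ a smooth curve of square $2p-1$, so its two branches have distinct tangents. Hence the branch other than $\gamma$ is a curvette of the first exceptional curve, and $\gamma$ has type $(p-2,p-1)$. Resolving $\gamma$ to normal crossings takes $p-2$ further blow-ups, which lower $A^2$ only to $p+1$. But $A^2<0$ in $X$, so more points of $\gamma$ are blown up. It follows that $(p-2,p-1)$ is the first Puiseux pair of $J$, that $J$ has exactly two pairs, and that $\gamma$ is a curvette of the tip of $T_J$.

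Thus $J$ is a $(p_1,q_1)$-cable of $T_{p-2,p-1}$, with $q_1=\gamma\cdot\gamma_B$, and
\[
d=q_1+(p-2)p_1,\qquad N(B)=p_1q_1,\qquad\lambda(B)=q_1-(p^2-5p+5)p_1 .
\]
The first and third equations, with \eqref{eq:k1}, give $p_1=p\ell/(p-1)$. The second then gives $q_1=(p-1)(p^2\ell+2)/p$, which is not an integer. This rules out $\varepsilon=1$.

\subsection{The case $\varepsilon=-1$}

Now $y\geqslant1$, and \eqref{eq:main} gives $u>2y$ and $r>2ey$. Therefore
\[
u\geqslant3,\qquad r\geqslant7,\qquad\rho\geqslant3,\qquad p\geqslant16,\qquad d\geqslant48 .
\]
In particular $G\neq B$. So $R_1$ is a chain in the twig, and $R_2$ is a connected part of the main branch containing $Q_J$.

By \eqref{eq:noline}, every component of $Z_0$ joins $R_1$ to $R_2$. Hence $Z_0$ is a multiple of a single curve $A$, which lies in a fiber $F\supset R_1\cup R_2$. Put
\[
a=\deg A,\qquad t=t(A),\qquad \xi=s(A)/d,\qquad v=a/d,\qquad \Delta=d-\rho-1 .
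\]
The triple $(a,t,\xi d)$ is proportional to $(j_0,\,u-y,\,s_0)$, where $s_0=yq-(eu+\rho d)/p$ by \eqref{eq:j0}. Note that $\xi\geqslant\beta/d>1/3$.

\begin{lemma}\label{lem:estimates}
The following inequalities hold:
\[
t>3\xi,\qquad \frac tp<\frac{(u-1)\xi}{\Delta},\qquad v<\frac{u\xi}\Delta,\qquad \frac{vq}d<\frac{3\xi}8,\qquad v<\frac1e,\qquad v<\frac{2t}p .
\]
\end{lemma}

\begin{proof}
Let $j$ be the least multiple of $p$ with $jd\geqslant q$. Lemma~\ref{lem:realize} gives a contact curve $Z$ of degree $j$ that misses the twig. A vertical component of $Z$ would meet $G\cup R_2$ exactly once, because $G$ is a section that already meets $F$ in $R_2$. By \eqref{eq:noline}, then, $Z$ meets some $G_i$ with $i<e$. Hence
\[
jd\geqslant p\sigma_{G_{e-1}}=(r+u)q-(e-1)>3\rho q .
\]
If $j\neq p$ then $jd<2q$, so in fact $j=p$ and $pd>3\rho q$. In particular $r\leqslant3\rho<p/3$. It follows that $y<u/6$ and $\Delta>15d/16$.

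By \eqref{eq:main}, $2py=u(3\rho+1-u)-\rho^2\leqslant u(\rho+1)$. So
\[
\frac\xi t<\frac{yq}{(u-y)d}<\frac6{5u}\cdot\frac{py}{3\rho}\leqslant\frac{\rho+1}{5\rho}<\frac13 .
\]

Next, $s_0>q-1-\rho d/p>q\Delta/d>d\Delta/p$, and $j_0<ud/p$. The second, third and fourth inequalities follow from these, since $t=(u-y)\xi d/s_0$, $v=\xi j_0/s_0$ and $u/p<1/3$. The last two follow from $v\leqslant j_0/d<u/p$ and $v/t=j_0/((u-y)d)$.
\end{proof}

Let $\mathcal L\subset\Z^2$ be the lattice of pairs $(j,n)$ with $jd\equiv nq\pmod p$. It has index $p$.

\begin{lemma}\label{lem:fiber}
The vector $(a,t)$ is primitive in $\mathcal L$, and $A^2=-1$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\Pic X$ be the orthogonal complement of $\Ct$ and $E_*$. Formula \eqref{eq:ts} holds for all classes in $\Lambda$, and $(\deg,t)$ maps $\Lambda$ to $\mathcal L$. This map is onto. Indeed, $Q$ is unimodular, so the degree of a class and its intersections with the components of $Q$ can be prescribed freely; moreover the tip of the twig has $p_V=1$, and the $\sigma_V$ generate $\Z$. The curves $G_2,\dots,G_e$ and the components of $R_1\cup R_2$ lie in the kernel. The class $\Phi$ maps to $(d,eu)$, and $s(\Phi)=rq-e$.

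The number of components of $D$ equals the rank of $\Pic X$. Counting fiber components shows that $F$ has at most two components outside $D$, and that if it has two, then $\Phi$ and $F$ are the only reducible fibers.

Let $n_A$ be the multiplicity of $A$ in $F$. Then $n_At\leqslant eu$, and $y/(u-y)<r/(2p-r)$, so
\[
n_A\,s(A)<\frac{eu\,yq}{u-y}<\frac{(p-r)\,rq}{2p-r}<\frac{rq}2 .
\]
Hence $F$ has a second component $A_1\not\subset D$, whose multiplicity $n_1$ satisfies $n_1s(A_1)>rq/2-e>eq$.

The group $\Pic X$ is generated by $G$ and the components of $\Phi$ and $F$. We may omit $\Ct$, since $\Phi\sim F$. For a class in $\Lambda$, the coefficients of $E_*$ and $G_1$ then vanish. So $\mathcal L$ is generated by the images of $A$ and $A_1$, and $(a,t)$ is primitive.

Since $s(A_1)>0$, the curve $A_1$ meets a component $V\subset R_2$. It cannot also meet $R_1$ or $G$, so it meets $E$ by \eqref{eq:noline}. Thus $n_1\leqslant e$, and $p\sigma_V=s(A_1)>q$. This means that $V$ lies in the chain strictly between $G$ and $B$.

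Suppose $A^2\neq-1$. Then $A_1$ is the only $(-1)$-curve in $F$. The component $V_0\subset F$ that meets $G$ has multiplicity one, so $F$ contracts onto $V_0$. In reverse, $F$ arises from $V_0$ by blow-ups, each after the first centered on the preceding exceptional curve. In such a configuration every branching component lies on the path from $V_0$ to the last curve, $A_1$. But $B$ is a branching component of $F$ and is not on this path.
\end{proof}

\begin{lemma}\label{lem:xi}
We have $\xi<2$.
\end{lemma}

\begin{proof}
Suppose $\xi\geqslant2$. By Lemma~\ref{lem:fiber} there is $(j,n)\in\mathcal L$ with $an-jt=p$, and we may arrange $d-a\leqslant j<d$. Then $n>0$, and $s=jd-nq$ satisfies
\begin{equation}\label{eq:lower}
as=j\xi d-pq\geqslant d^2\big(\xi(1-v)-1\big)-e .
\end{equation}
By Lemma~\ref{lem:estimates}, $\xi-vq/d+v(3-\xi)>5\xi/8+v(3-\xi)>1$. For the last step, consider $\xi\leqslant3$ and $\xi>3$ separately, and use $v<1/3$. Thus $\xi(1-v)-1>v(q/d-3)$. Since $a>q/d>3$, we have $a(e-1)>e$, and \eqref{eq:lower} gives $s>q-3d+1-e$.

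By Lemma~\ref{lem:realize} there is a contact curve $Z$ of degree $j$ with $s(Z)=s$. The equality in \eqref{eq:lower} shows that $x(Z)<x(A)$. So some component $Z'$ of $Z$ has $x(Z')<x(A)=x(Z_0)$. This contradicts Lemmas~\ref{lem:bezout} and~\ref{lem:z0}.
\end{proof}

The two branches of $A$ are curvettes of components $V_1\subset R_1$ and $V_2\subset R_2$, with $p_{V_1}=t$ and $p\sigma_{V_2}=\xi d$. Put $n=pq_{V_1}-tq$. This quantity equals $1$ for $E$ and increases along the twig, so $n\geqslant2$. We have
\[
A^2=a^2-N(V_1)-2\gamma_{V_1}\cdot\gamma_{V_2}-N(V_2),\qquad K_X\cdot A=-3a+\lambda(V_1)+\lambda(V_2)-2 ,
\]
and both equal $-1$. Using $ad=tq+\xi d$, \eqref{eq:toric} and \eqref{eq:basic}, these equations become
\begin{align}
\frac{tn}p&=1-N(V_2)+\frac{\xi^2d^2}{pq}+\frac{ea^2}{pq},\label{eq:square}\\
3\xi+1-\lambda(V_2)&=\frac{n+(e-1)t}p-\frac{3et}{pd}.\label{eq:canonical}
\end{align}
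Here $ea^2/(pq)<ev^2<v<2t/p$. So \eqref{eq:square} and Lemma~\ref{lem:xi} give $N(V_2)<1+\xi^2<5$. A singular curvette has $N\geqslant6$. Hence $\gamma_{V_2}$ is smooth, and $\lambda(V_2)=N(V_2)+1$. We record that
\begin{equation}\label{eq:last}
(e-1)u+2=p-3\rho+1\leqslant p\Delta/d ,
\end{equation}
where the inequality holds because $(3\rho-1)d\geqslant(\rho+1)p$.

\textbf{Case $N(V_2)\in\{2,3,4\}$.} Here $\xi>\sqrt{N(V_2)-1}\geqslant1$, so $t\geqslant4$. The Cauchy--Schwarz inequality for the multiplicities of $\gamma_{V_2}$ and $C$ gives $(\xi d)^2\leqslant pq\,N(V_2)$. So \eqref{eq:square} gives $n/p<1/4+2/p\leqslant3/8$. By Lemma~\ref{lem:estimates} and \eqref{eq:last}, $(e-1)t/p<\xi p/d\leqslant\xi/3$. Now \eqref{eq:canonical} yields
\[
\xi<\tfrac38\big(N(V_2)+\tfrac38\big).
\]
In the three cases the right side is less than $1$, $\sqrt2$ and $\sqrt3$ respectively. This is a contradiction.

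\textbf{Case $N(V_2)=1$.} Here $V_2$ is the first exceptional curve, and $\xi=\beta/d$. Inequality \eqref{eq:orevkov} gives $3\xi-1>\xi^2-(e-1)\xi/d$. Since $t>3\xi>1$, equation \eqref{eq:square} and Lemma~\ref{lem:estimates} give
\[
\frac np<\frac{\xi^2}2+\frac{2ev}p<\frac{\xi^2}2+\frac{2\xi}\Delta .
\]
Inserting these bounds, and the bound on $t/p$, into \eqref{eq:canonical}, we find
\[
\frac{\xi^2}2<\frac{(e-1)\xi}d+\frac{2\xi}\Delta+\frac{(e-1)(u-1)\xi}\Delta<\frac{((e-1)u+2)\,\xi}\Delta\leqslant\frac{p\xi}d .
\]
Thus $\beta<2p$, which is false. This rules out $\varepsilon=-1$.

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:line}}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
By \cite{FLMN2}, the cusp has at least two Puiseux pairs. If $\cp\setminus C$ contained no affine line, then neither value of $\varepsilon$ would be possible, by the last two subsections.
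\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kbar(C)=2$. The surface $\cp\setminus C$ is smooth and $\mathbb Q$-acyclic. By a theorem of Miyanishi and Tsunoda \cite{MT}, extending work of Zaidenberg \cite{Za}, such a surface of log general type contains no affine line. Theorem~\ref{thm:line} therefore gives $\Ct^2\geqslant-2$.

The reverse inequality is well known. If $\Ct^2=-1$, then $\Ct+E_*$ is a fiber of a ruling, and has intersection $2$ with $D$. If $\Ct^2\geqslant0$, then after blowing up $\Ct^2$ times the point where $\Ct$ meets the rest of the boundary, $\Ct$ becomes a fiber and has intersection $1$ with the boundary. In either case $\kbar\leqslant1$.

So $\Ct^2=-2$. Tono's theorem \cite{To2} states that a rational unicuspidal curve with $\kbar=2$ and $\Ct^2=-2$ is projectively equivalent to one of Orevkov's curves.
\end{proof}

\subsection{Final remarks}

The numerical types allowed by Proposition~\ref{prop:c} do occur. Tono's curves of degree $a^2+1$ have $p=a$ and $(u,r,\rho)=(1,1,1)$. His curves of degree $8n^2+4n+1$ have $p=4n+1$, $e=n$ and $(u,r,\rho)=(4,1,2)$. In both families $\varepsilon=1$ and $y=0$.

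Our argument does not address curves with several cusps. In that setting Theorem~\ref{thm:bl} involves the semigroups of all the cusps at once, and we know of no substitute for Lemma~\ref{lem:window}.

\end{document}
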